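# The sharp stabilization bound for Heegaard splittings of non-Haken 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two Heegaard splittings of genus $p$ and $q$ of a closed non-Haken 3-manifold have a common stabilization of genus $p+q$. This bound is attained for every $p=q\ge 2$. In an arbitrary irreducible manifold it holds unless both genus $p+q$ stabilizations are amalgamations along incompressible surfaces. We also show that every closed hyperbolic 3-manifold has finite covers containing two Heegaard surfaces of minimal genus $g$ that need $(1-\varepsilon)g$ stabilizations to become isotopic, even as unoriented surfaces.

## 1. Introduction

All manifolds are orientable, and non-Haken manifolds are assumed irreducible. A *Heegaard splitting* is a transversely oriented Heegaard surface $P$. We write $P^{(r)}$ for its stabilization of genus $r$. By the Reidemeister–Singer theorem, for any two splittings $P,Q$ of a closed 3-manifold there is an $r$ with $P^{(r)}$ isotopic to $Q^{(r)}$. The least such $r$ is the *stable genus* $s(P,Q)$. The stabilization problem asks how large it can be in terms of the genera $p\le q$.

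**Known upper bounds.** Rubinstein and Scharlemann [RS] proved $s\le 5p+8q-9$ for non-Haken manifolds. A preprint of Johnson [J3] gives $s\le 2p+\frac32q-1$ in general. Takao [Ta2] conjectured that $P$ and $Q$ are always related by at most $p+q$ stabilizations and destabilizations. This is equivalent to $s\le p+q$.

**Known lower bounds.** Bachman [Ba3], Hass–Thompson–Thurston [HTT] and Johnson [J1, J2] disproved the older conjecture that one stabilization suffices. In [HTT], a genus $g$ splitting needs $g$ stabilizations to become isotopic to the same surface with the opposite orientation. For unoriented surfaces in closed manifolds, Bachman's examples need $g/2-3$ stabilizations. The best bound is $g/2$, due to Takao [Ta1], who refined [J2]. (Bachman's preliminary report, arXiv:0806.4689, announced $g-3$. The final paper proves $g/2-3$.)

Call a splitting *amalgamated* if there are disjoint families of compressing discs on its two sides such that compressing along both, and discarding spheres, gives a nonempty incompressible surface. Any stabilization of an amalgamated splitting is amalgamated.

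**Theorem A.** *Let $P,Q$ be Heegaard splittings of genus $p,q$ of a closed irreducible 3-manifold $M$. Then $P^{(p+q)}$ and $Q^{(p+q)}$ are isotopic, or both are amalgamated. In particular,*
$$s(P,Q)\le p+q$$
*if $M$ is non-Haken, or more generally if $M$ contains no incompressible surface of genus less than $p+q$.*

This proves Takao's conjecture for non-Haken manifolds and determines the optimal bound there.

**Corollary.** *For each $g\ge2$, the largest number of stabilizations needed to make two genus $g$ splittings of a closed non-Haken 3-manifold isotopic is exactly $g$.*

*Proof.* Theorem A gives the upper bound. Li [Li, Theorem 1.1] constructed non-Haken manifolds with genus $g$ splittings of arbitrarily large Hempel distance $d$. By [J1], the stable genus of such a splitting and its reverse is at least $\min\{2g,d/2\}$. ∎

Theorem A also shows that in a non-Haken manifold of Heegaard genus $g_0$, *every* splitting becomes a stabilization of a given minimal one after $g_0$ stabilizations. The earlier bounds on this number grew with the genus of the splitting.

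Our second theorem shows that a general bound cannot be asymptotically smaller than $p+q$, even for unoriented surfaces of minimal genus.

**Theorem B.** *Let $M_0$ be a closed hyperbolic 3-manifold and let $\varepsilon>0$. There are finite covers of $M_0$, of arbitrarily large Heegaard genus $g$, containing two genus $g$ Heegaard surfaces that need at least $(1-\varepsilon)g$ stabilizations to become isotopic as unoriented surfaces.*

We do not settle Takao's conjecture when both genus $p+q$ stabilizations are amalgamated.

**Method.** For Theorem A we assign a weight to each compression of each surface of genus at most $p+q$. The weights form a cocycle, and their total along a sweepout records its genus $p+q$ stabilization. The construction uses the weak reduction of Casson and Gordon [CG] and ideas from Bachman's theory of critical surfaces [Ba1, Ba2].

We then evaluate the cocycle on the boundaries of the unions $A_t\cup B_s$, where $A_t$ and $B_s$ are the growing handlebodies of the two sweepouts. The parameter space is the Rubinstein–Scharlemann graphic. These boundaries can have enormous genus, but an Euler characteristic count shows that the excess is removed by compressions of weight zero.

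The proof of Theorem B, in §6, is independent. It combines the harmonic maps of [HTT] with the Thurston norm.

## 2. Discs

In §§2–4, $M$ is closed, irreducible and not $S^3$. A *surface* is closed, embedded and transversely oriented, and may be disconnected. Incompressible surfaces have no sphere components.

A *disc for* a surface $F$ is an embedded disc $D$ with $D\cap F=\partial D$. It is *lower* or *upper* according to the side on which it leaves $F$. It is *essential* if $\partial D$ is essential in $F$. A *system* $\mathcal D$ is a finite set of disjoint discs for $F$. We write $F/\mathcal D$ for the result of surgery along it, and $F/\mathcal D\mathcal E$ for $F/(\mathcal D\cup\mathcal E)$. The copies of the discs in $F/\mathcal D$ are *scars*.

A connected surface is *local* if it lies in a ball. Compression bodies may be handlebodies or products, and have no spheres in their negative boundary $\partial_-$. A system in a compression body $C$ is *complete* if it cuts $C$ into balls and a collar of $\partial_-C$.

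We use three standard facts. The first two follow from innermost circle and outermost arc arguments; see [Bo].

**(F1)** If $F$ is local, so is every component of $F/\mathcal D$. If $F$ is connected and not local, then $M\setminus F$ is irreducible. In that case a disc for $F$ is determined up to isotopy by its side and its boundary, and surgery along an inessential disc only isotopes $F$ and splits off a sphere.

**(F2)** A connected non-local $F$ has lower and upper *characteristic compression bodies* $C_-$ and $C_+$, unique up to isotopy. Every system for $F$ can be isotoped into $C_-\cup C_+$, and the exterior of $C_-\cup C_+$ has incompressible boundary. In any compression body:

- every system extends to a complete system;
- any two complete systems are joined by a sequence of complete systems with consecutive terms disjoint;
- any two essential discs are joined by a sequence of essential discs with consecutive terms disjoint.

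**(F3)** (Haken's lemma [CG, Lemma 1.1].) Let $F$ be a Heegaard surface of a compact manifold $Y$, and let $\mathcal S$ be a family of disjoint compressing discs for $\partial Y$. There is a family $\mathcal S'$ of disjoint discs, with $\partial\mathcal S'$ isotopic to $\partial\mathcal S$, each of which meets $F$ in one circle. Moreover, each compression body has a complete system disjoint from $\mathcal S'$.

Let $F$ be connected and non-local, and let it lie in the interior of a compact submanifold $N$. Define a flag complex $\Gamma_N(F)$ as follows. A vertex is a side of $F$ together with an isotopy class of essential curves that bound discs for $F$ in $N$ on that side. Two vertices are adjacent if their curves can be made disjoint. Adjacent vertices are represented by disjoint discs.

The next lemma is essentially due to Bachman [Ba2]. We include a short proof.

**Lemma 2.1.** *The complex $\Gamma_N(F)$ is nonempty, connected and simply connected in each of the following cases:*

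*(a) $N$ is a handlebody;*

*(b) $F$ is a Heegaard surface of $N$, and $\partial N$ is compressible in $N$.*

*Proof.* Let $\Delta$ be a complete system for $N$ in case (a), and a compressing disc for $\partial N$ in case (b).

Suppose $F'$ is isotopic to $F$ in $N$ and transverse to $\Delta$. Then some curve of $F'\cap\Delta$ is essential in $F'$. Otherwise we could surger $\Delta$ off $F'$ without changing $\partial\Delta$. In case (a) this makes $F'$ local. In case (b) it compresses the negative boundary of a compression body. Both are impossible. Among the essential curves take one that is innermost in $\Delta$. After surgery along the inessential curves inside it, it bounds a disc for $F'$.

Fix a product neighbourhood $\Delta\times I$. Let $\phi_x$ be a family of diffeomorphisms of $N$ isotopic to the identity, parametrized by a compact polyhedron. A *label at $x$* is a vertex of $\Gamma_N(F)$ whose curve is represented by a component of a transverse intersection $F\cap\phi_x^{-1}(\Delta\times\{u\})$, for some $u$. Every $x$ has a label. A label at $x$ is a label at all nearby points. Any two labels at $x$ are equal or adjacent. Take a fine triangulation of the parameter space, and give each vertex a label valid on its closed star. This defines a simplicial map to $\Gamma_N(F)$.

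Given finitely many essential discs $D_i$ for $F$, we may assume that $\Delta\times I$ contains none of them. Let $\psi_i^a$, $a\in[0,1]$, be an isotopy starting at the identity, supported very near $D_i$, that shrinks $D_i$ until it misses $\Delta\times I$. Every label for $\psi_i^1$ is equal or adjacent to $D_i$. So the family $\psi_i^a$ joins $D_i$ to a label for the identity. This proves connectedness.

Now take an edge loop. After repeating vertices, we may represent it by discs $D_1,\dots,D_m$ with cyclically consecutive terms disjoint. The families $\psi_i^a\psi_{i+1}^b$, $(a,b)\in[0,1]^2$, fit together around the identity to form a family over a 2-disc. The boundary of this disc is a union of arcs $J_i$, where $J_i$ is the set on which $\psi_i$ has exponent $1$. The arc $J_i$ maps into the star of $D_i$. The point $J_i\cap J_{i+1}$ maps to a vertex that spans a simplex with $D_i$ and $D_{i+1}$. The image of the boundary is therefore homotopic to the given loop, and it bounds a disc. ∎

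## 3. A cocycle on compressions

Fix an integer $r$. Let $\Lambda$ be the free abelian group on the isotopy classes of genus $r$ Heegaard splittings of $M$ that are not amalgamated. For a connected surface $F$ of genus at most $r$, define $[F]\in\Lambda$ as follows. If $F$ is a Heegaard surface of $M$ and $F^{(r)}$ is not amalgamated, then $[F]$ is the class of $F^{(r)}$. In all other cases $[F]=0$.

Note that $[F]=0$ whenever $F$ is disjoint from a nonempty incompressible surface, because handlebodies contain no such surfaces.

**Proposition 3.1.** *There is an isotopy invariant $\omega(F,D)\in\Lambda$, defined for connected surfaces $F$ of genus at most $r$ and discs $D$ for $F$, with the properties below. For a disconnected surface, $\omega$ refers to the component containing $\partial D$.*

*(i) $\omega(F,D)=0$ if $D$ is lower, if $D$ is inessential, or if $F$ is local.*

*(ii) For disjoint discs $D$ and $D'$,*
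$$\omega(F,D)+\omega(F/D,D')=\omega(F,D')+\omega(F/D',D).$$
*Hence the total $\omega(F,\mathcal D)$, obtained by surgering along a system one disc at a time, does not depend on the order.*

*(iii) Suppose $F$ is a Heegaard surface of a submanifold whose boundary is empty or incompressible in $M$. If $\mathcal E$ is a complete system for its upper compression body, then $\omega(F,\mathcal E)=[F]$.*

By (i) and (ii), the weight of an upper disc is unchanged by surgery along lower discs disjoint from it. We use this repeatedly.

*Proof.* We use induction on the genus of $F$.

If $F$ is local, set $\omega(F,\cdot)=0$. Then (ii) holds by (F1). Property (iii) does not apply, since the submanifold would have empty boundary by (F1), and $M$ would be $S^3$.

Suppose $F$ is not local, and let $N=C_-\cup C_+$ be as in (F2). In the situation of (iii), the submanifold there is $N$. By (F1), any isotopy invariant satisfying (i) also satisfies (ii) when one of the discs is inessential. So we need only define $\omega(F,E)$ for essential discs $E\subset C_+$. Surgery along an essential disc gives components of smaller genus, on which $\omega$ is already defined.

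**Step 1: reduction to a single constant.** Put
$$\Omega(E)=\omega(F/E,\mathcal E'),\qquad\text{where }\{E\}\cup\mathcal E'\text{ is complete for }C_+.$$
This is independent of $\mathcal E'$. Indeed, by (F2), applied to $C_+$ cut along $E$, it suffices to compare two disjoint choices. Each disc of one is inessential after surgery along the other, so both give the same value as their union.

For disjoint essential discs $D\subset C_-$ and $E\subset C_+$, put
$$\tau(D,E)=\omega(F/D,E)+\Omega(E).$$

**Claim.** *All such pairs have the same value of $\tau$. If $\partial N$ is empty or incompressible in $M$, this value is $[F]$.*

Granting the claim, let $\tau_F$ be the common value, or $[F]$ if there are no such pairs. Define
$$\omega(F,E)=\tau_F-\Omega(E).$$
This is isotopy invariant. For a lower and an upper disc, (ii) is the equation $\tau(D,E)=\tau_F$. For two upper discs $E,E'$, both sides of (ii) equal $\tau_F-\omega(F/EE',\mathcal E'')$, where $\mathcal E''$ completes $\{E,E'\}$. The total over a complete system is $\tau_F$, which gives (iii). (If $C_+$ is a product, both sides of (iii) vanish.) It remains to prove the claim.

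**Step 2: compressible boundary.** Let $\mathcal D\subset C_-$ and $\mathcal E\subset C_+$ be disjoint nonempty systems of essential discs, and let $\mathcal E\cup\mathcal E'$ be complete for $C_+$. For $D\in\mathcal D$ and $E\in\mathcal E$, induction gives
$$\omega(F/D,E)=\omega(F/\mathcal D,E),\qquad \omega(F/E,\mathcal E\setminus E)=\omega(F/\mathcal DE,\mathcal E\setminus E).$$
Therefore
$$\tau(D,E)=\omega(F/\mathcal D,\mathcal E)+\omega(F/\mathcal E,\mathcal E').\tag{1}$$
The right side does not depend on the choice of $D$ and $E$. So we obtain a simplicial 1-cocycle on $\Gamma_N(F)$ by assigning $\tau(D,E)$ to each edge from a lower vertex to an upper vertex, and zero to edges within one side.

This has the following consequence.

$(*)$ *Suppose $F$ is a Heegaard surface of $Y\subset N$ and $\partial Y$ is compressible in $Y$. Then $\tau$ is constant on pairs of discs in $Y$.*

Indeed, by Lemma 2.1(b), the cocycle on $\Gamma_Y(F)$ is the coboundary of a function on the vertices. By (F2), that function is constant on the lower vertices and constant on the upper vertices.

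If $\partial N$ is compressible in $M$, then it is compressible in $N$ by (F2), and $(*)$ proves the claim. From now on assume that $\partial N$ is empty or incompressible in $M$. Let $\tau_0$ be any value of $\tau$. We must show that $\tau_0=[F]$.

**Step 3: maximal weak reduction.** For a surface $G$, let $\kappa(G)$ be the sum of $2\,\mathrm{genus}-1$ over its non-spherical components. Surgery along an essential curve lowers $\kappa$. Among the pairs $(\mathcal D,\mathcal E)$ of Step 2 with value $\tau_0$, choose one for which $F^*=F/\mathcal D\mathcal E$ minimizes $\kappa$. Following [CG], we show that the non-spherical part of $F^*$ is incompressible in $M$.

Suppose not. An innermost circle argument gives an essential disc $\Delta\subset N$ for $F^*$. We assume that $\Delta$ is lower; the other case is symmetric.

Let $C\subset C_+$ be the compression body formed from a collar of $F$, a neighbourhood of $\mathcal E$, and the balls bounded by the resulting spheres. Put $Y=C_-\cup C$, and extend the discs of $\mathcal D$ vertically across the collar. After moving $\partial\Delta$ off the scars, we may regard $\Delta$ as a compressing disc for $\partial_-C$ in $Y$, disjoint from the extended discs. Let $\mathcal S$ consist of $\Delta$ and those extended discs whose boundaries are essential curves of $\partial_-C$. Then
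$$\kappa(\partial_-C/\mathcal S)<\kappa(F^*).$$

Apply (F3) to obtain $\mathcal S'$ and a complete system $\mathcal E_1$ of essential discs for $C$ disjoint from $\mathcal S'$. The system $\mathcal E_1$ is nonempty because $C$ is not a product. Also $\mathcal D_1=\mathcal S'\cap C_-$ is a nonempty system of essential lower discs. The annuli $\mathcal S'\cap C$ lie in the product part of $C$ cut along $\mathcal E_1$. Hence $F/\mathcal D_1\mathcal E_1$ is homeomorphic to $\partial_-C/\mathcal S$, up to spheres. By $(*)$, the pair $(\mathcal D_1,\mathcal E_1)$ still has value $\tau_0$. This contradicts minimality.

**Step 4: computing $\tau_0$.** Suppose first that some sphere of $F^*$ has scars of both $\mathcal D$ and $\mathcal E$. Choose a circle on it that separates the two kinds. This circle is essential in $F$ and bounds both a lower disc $D_0$ and an upper disc $E_0$. By (1), we may replace one disc at a time to get $\tau_0=\tau(D_0,E_0)$, where the two boundaries are pushed apart.

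The sphere $D_0\cup E_0$ bounds a ball in $M$. The ball misses the incompressible surface $\partial N$, so it lies in $N$. Thus $F/E_0$ consists of a local surface and a Heegaard surface $F_1$ of $N$. By Waldhausen's theorem [Wa], $F$ is a stabilization of $F_1$. The disc $E_0$ is inessential for $F/D_0$, so induction gives
$$\tau_0=\Omega(E_0)=[F_1]=[F].$$

Otherwise, each sphere of $F^*$ has scars of only one kind and bounds a ball in $C_-$ or $C_+$. Discard these spheres. Since $F$ is connected, some component of $F^*$ has scars of both kinds, so what remains is a nonempty incompressible surface. Hence either $N\ne M$ or $F$ is amalgamated, and in both cases $[F]=0$.

The remaining surface cuts $N$ into submanifolds with nonempty incompressible boundary. Their Heegaard surfaces are the non-spherical components of $F/\mathcal D$ and of $F/\mathcal E$. The systems $\mathcal E$ and $\mathcal E'$, respectively, are complete for their upper compression bodies. By (iii) in smaller genus, both terms in (1) vanish. So $\tau_0=0=[F]$. ∎

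Inside a handlebody the cocycle has a primitive.

**Lemma 3.2.** *Let $W\subset M$ be a handlebody. There is a $\Lambda$-valued function $\Pi_W$ on surfaces in $\operatorname{int}W$ whose components have genus at most $r$, such that*
$$\Pi_W(F)=\omega(F,D)+\Pi_W(F/D)\tag{2}$$
*for every disc $D\subset W$ for $F$. It is additive over components, invariant under isotopy in $W$, and zero on local surfaces.*

*Proof.* Use induction on the genus of a connected surface $F$. If $F$ is local, set $\Pi_W(F)=0$. Otherwise define $\Pi_W(F)$ by (2), using an essential disc $D\subset W$. Since $W\setminus F$ is irreducible, the result depends only on the vertex of $\Gamma_W(F)$ represented by $D$. Adjacent vertices give the same result, by (ii) and induction. The complex is nonempty and connected by Lemma 2.1(a). Finally, surgery along an inessential disc only isotopes $F$ in $W$ and splits off a sphere, so (2) holds for such discs too. ∎

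## 4. Surfaces of large genus

In this section $F=\partial U$, where $U$ is a compact 3-dimensional submanifold on the lower side of $F$. There is no bound on the genus of $F$.

Call an upper disc $E$ *tame* if there is a lower system $\mathcal D$, disjoint from $E$, such that the component of $F/\mathcal D$ containing $\partial E$ has genus at most $r$. In that case define
$$\omega(F,E)=\omega(F/\mathcal D,E).$$
Similarly, suppose that $F$ and a lower system $\mathcal D$ lie in the interior of a handlebody $W$, and that all components of $F/\mathcal D$ have genus at most $r$. Define $\Pi_W(F)=\Pi_W(F/\mathcal D)$.

**Lemma 4.1.** *These values do not depend on $\mathcal D$.*

*Proof.* Let $\mathcal D$ and $\mathcal D'$ be two choices. If their union is a system, both give the same value as the union.

Otherwise surger a disc $D\in\mathcal D$ along an innermost or outermost subdisc of $\mathcal D'$. Replace $D$ by the resulting disc or pair of discs, pushed off $D$. The new system $\mathcal D_1$ meets $\mathcal D'$ in fewer components. It still misses $E$, or still lies in $W$, as appropriate. The curve $\partial D$ bounds a disc in $F/\mathcal D_1$, and in the first setting this disc misses $\partial E$. So $\mathcal D_1$ satisfies the genus condition. Since $\mathcal D\cup\mathcal D_1$ is a system, $\mathcal D_1$ gives the same value as $\mathcal D$. Now repeat. ∎

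In particular, suppose $D$ is a lower disc disjoint from $E$, and $E$ is tame for $F/D$. Then $E$ is tame for $F$, and
$$\omega(F,E)=\omega(F/D,E).\tag{3}$$

For a closed surface $G$ with components $G_i$, put
$$c(G)=\sum_i\max\{0,\ \mathrm{genus}(G_i)-1\}.$$
Surgery along a curve lowers $c$ by one if the curve is essential in a component of genus at least two. Otherwise it leaves $c$ unchanged. If $c(G)\le r-1$, then all components of $G$ have genus at most $r$.

The next lemma is the source of the number $p+q$.

**Lemma 4.2.** *Let $U=A\cup B$, where $A$ and $B$ are compact submanifolds with transverse boundaries $P$ and $Q$. Let $\mathcal C$ be the set of curves of $P\cap Q$ that are null-homotopic in $U$. Then $\mathcal C$ bounds a lower system $\mathcal D$ for $F=\partial U$, and every such system satisfies*
$$c(F/\mathcal D)\le c(P/\mathcal C)+c(Q/\mathcal C).$$
*Here $P/\mathcal C$ and $Q/\mathcal C$ denote abstract surgery along the curves.*

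*Proof.* The curves lie on $F$, so the system exists by Dehn's lemma.

Cut $P$ and $Q$ along $P\cap Q$, and cap each boundary curve belonging to $\mathcal C$ with an abstract disc. Call the resulting connected surfaces *pieces*. No piece is a disc: since $P\cup Q\subset U$, its boundary would be null-homotopic in $U$ without belonging to $\mathcal C$. So every piece is a sphere or has $\chi\le0$.

Each of $P/\mathcal C$, $Q/\mathcal C$ and $F/\mathcal D$ is obtained by gluing pieces along their boundaries. For each of them, $2c$ is the sum of $-\chi$ over its non-spherical pieces. Every piece occurs once in $P/\mathcal C\sqcup Q/\mathcal C$, and at most once in $F/\mathcal D$. ∎

**Lemma 4.3.** *Let $\mathcal D$ be a lower system, and let $E$ be an upper disc whose boundary meets $\partial\mathcal D$ transversely in at most two points. There is a lower system $\mathcal D'$, disjoint from $E$ and contained in any given neighbourhood of $F\cup\mathcal D$, with*
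$$c(F/\mathcal D')\le c(F/\mathcal D)+1,\qquad c(F/\mathcal D'E)\le c(F/\mathcal D).$$
*Given a curve $\gamma\subset F$ disjoint from $\partial E$, we can also arrange that $|\gamma\cap\partial\mathcal D'|\le|\gamma\cap\partial\mathcal D|$.*

*Proof.* If $E$ misses $\mathcal D$, there is nothing to do. If it meets only one disc $D_1$, delete $D_1$. If it meets two discs $D_1$ and $D_2$, replace both by their band sum along an arc of $\partial E$. This band sum misses $E$, and meets $\gamma$ as often as $D_1\cup D_2$ did.

Call the result $\mathcal D'$. In both cases $F/\mathcal D'D_1$ is homeomorphic to $F/\mathcal D$ up to spheres. This gives the first inequality.

The second inequality can fail only if $c(F/\mathcal D')=c(F/\mathcal D)+1$. In that case $\partial D_1$ lies on a component of $F/\mathcal D'$ of genus at least two, and hence so does $\partial E$. If $\partial E$ is essential there, surgery along $E$ lowers $c$, and we are done.

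If instead $\partial E$ bounds a disc $\delta\subset F/\mathcal D'$, then it meets $\partial D_1$ twice, so no band sum was made. Isotope the arc $\partial D_1\cap\delta$ across $\delta$ until it runs parallel to $\partial E$, just outside $\delta$. Restore this modified $D_1$ to the system. The new system misses $E$, has the original value of $c$, and has no additional intersections with $\gamma$. ∎

## 5. Proof of Theorem A

If $\min\{p,q\}\le1$ or $M=S^3$, the theorem follows from the classification of splittings of $S^3$ and lens spaces [Wa, BO], since a genus one splitting can be reversed after one stabilization. So assume that $p,q\ge2$ and $M\ne S^3$. Take $r=p+q$. We must prove that $[P]=[Q]$.

### The graphic

Choose sweepouts $f_1,f_2:M\to[0,1]$ for $P$ and $Q$. The extreme level sets of each are spines of its two handlebodies, and there are no critical points elsewhere. Put
$$A_t=\{f_1\le t\},\quad P_t=\partial A_t,\qquad B_s=\{f_2\le s\},\quad Q_s=\partial B_s.$$

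Put the sweepouts in general position, as in [RS, KS]. The four spines are then disjoint. The pairs $(t,s)$ for which $P_t$ and $Q_s$ are tangent form a graph, the *graphic*. On an edge there is exactly one tangency, which is a centre or a saddle. A vertex is either a *crossing*, with two such tangencies at distinct points, or a *cusp*, where a centre and a saddle cancel.

We work in the square $[\epsilon,1-\epsilon]^2$, with $\epsilon$ small and generic. The four neighbourhoods $\{f_i\le\epsilon\}$ and $\{f_i\ge1-\epsilon\}$ of the spines are then disjoint. A spine meets each level surface of the other sweepout in a finite set. So, for small $\epsilon$:

**(S)** On the sides $t=\epsilon$ and $t=1-\epsilon$, every curve of $P_t\cap Q_s$ is inessential in $Q_s$. On the sides $s=\epsilon$ and $s=1-\epsilon$, every curve is inessential in $P_t$.

Let $U=A_t\cup B_s$ and $F=\partial U$. At a point off the graphic, Lemma 4.2 gives a lower system $\mathcal D$ with
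$$\partial\mathcal D=\mathcal C\subset P_t\cap Q_s,\qquad c(F/\mathcal D)\le(p-1)+(q-1)=r-2.\tag{4}$$

### Weights on the edges

At a tangency, $df_1=\lambda\,df_2$ with $\lambda\ne0$. If $\lambda>0$, there is a local vector field along which both functions increase. In this case $U$ changes only by an isotopy as the edge is crossed.

If $\lambda<0$, the local model is
$$A=\{z\le0\},\qquad B=\{z\ge h(x,y)-\mu\},\qquad M\setminus U=\{0<z<h(x,y)-\mu\}.$$
As $\mu$ increases through zero, $U$ gains a handle:

- a 1-handle if $h=x^2+y^2$;
- a 2-handle if $h=x^2-y^2$;
- a 3-handle if $h=-x^2-y^2$.

The core of the 2-handle is the bigon $E=\{x=0,\ 0\le z\le-y^2-\mu\}$, for small $\mu<0$. Its boundary meets $P_t\cap Q_s$ in two points. By (4) and Lemma 4.3, $E$ is tame.

Give each 2-handle edge the weight $\omega(F,E)$, counted positively when the edge is crossed in the direction that attaches the handle. The weight is constant along the edge, by isotopy invariance. Give all other edges weight zero.

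### The weights around a vertex sum to zero

**Cusps.** Only cusps with $\lambda<0$ matter. There the 2-handle cancels a 3-handle or a 1-handle. In the first case $\partial E$ is inessential, so the weight is zero. In the second case $\partial E$ meets a lower disc $D$ exactly once. Let $D'$ be the band sum of two copies of $D$ along $\partial E$. It is disjoint from $E$ and cuts off a solid torus whose boundary contains $\partial E$. The union of this solid torus with a neighbourhood of $E$ is a ball. The weight is zero by (3) and Proposition 3.1(i).

**Crossings with at most one 2-handle.** If there is a 2-handle, its weight is unchanged by the other event. This is clear if the other event is an isotopy, and follows from (3) if it is a 1-handle. If it is a 3-handle, push a lower system off the small ball being added. The same system then computes both weights.

**Crossings with two 2-handles.** Let $F$ be the surface in the quadrant where neither handle has been attached, and let $E,E'$ be their disjoint cores. We need
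$$\omega(F,E)+\omega(F/E,E')=\omega(F,E')+\omega(F/E',E).\tag{5}$$
Take $\mathcal C$ and $\mathcal D$ as in (4). There are two cases.

*Case 1: some curve of $\mathcal C$ is essential in $P_t$.* Then $c(P_t/\mathcal C)\le p-2$, so $c(F/\mathcal D)\le r-3$. Apply Lemma 4.3 first to $E$ and then to $E'$, each time taking $\gamma$ to be the boundary of the other disc. This gives a lower system $\mathcal D''$ disjoint from $E\cup E'$, with $c(F/\mathcal D'')\le r-1$. It computes all four terms of (5). So (5) follows from Proposition 3.1(ii) for $F/\mathcal D''$.

*Case 2: every curve of $\mathcal C$ is inessential in $P_t$.* Consider the handlebody $W_1=\{f_1\ge\epsilon/2\}$. Its interior contains $F$, $E$, $E'$ and $P_t$. The curves of $\mathcal C$ are null-homotopic in $P_t\subset U\cap\operatorname{int}W_1$. By Dehn's lemma we may therefore choose $\mathcal D\subset\operatorname{int}W_1$.

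Lemma 4.3, applied to $E$, gives $\mathcal D'\subset\operatorname{int}W_1$ with $c(F/\mathcal D')\le r-1$. By (2),
$$\omega(F,E)=\Pi_{W_1}(F)-\Pi_{W_1}(F/E).\tag{6}$$
Moreover $c(F/\mathcal D'E)\le r-2$, and $\partial\mathcal D'$ meets $\partial E'$ at most twice. So the same argument applies to the surface $F/E$, the system $\mathcal D'$ and the disc $E'$. It gives
$$\omega(F/E,E')=\Pi_{W_1}(F/E)-\Pi_{W_1}(F/EE').$$
The left side of (5) thus equals $\Pi_{W_1}(F)-\Pi_{W_1}(F/EE')$. By symmetry, so does the right side.

It follows that the total weight along a path in the square depends only on its endpoints.

### The boundary of the square

Put $W_2=\{f_2\ge\epsilon/2\}$. By (S) and Dehn's lemma, on the sides $s=\epsilon$ and $s=1-\epsilon$ we may always choose $\mathcal D\subset\operatorname{int}W_1$. So $\Pi_{W_1}(F)$ is defined along these sides. It satisfies (6) at each 2-handle edge, and it is unchanged by isotopies, 1-handles and 3-handles. The total weight along such a side is therefore the initial value of $\Pi_{W_1}(F)$ minus its final value. The same holds on the other two sides, with $W_2$ in place of $W_1$.

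At the corners, $F$ is as follows.

| $(t,s)$ | $(\epsilon,\epsilon)$ | $(\epsilon,1-\epsilon)$ | $(1-\epsilon,\epsilon)$ | $(1-\epsilon,1-\epsilon)$ |
|---|---|---|---|---|
| $F$ | $P_\epsilon\sqcup Q_\epsilon$ | $Q_{1-\epsilon}$ | $P_{1-\epsilon}$ | $\emptyset$ |

Travel from $(\epsilon,\epsilon)$ to $(1-\epsilon,1-\epsilon)$ by way of $(\epsilon,1-\epsilon)$. The first side contributes
$$\Pi_{W_2}(P_\epsilon)+\Pi_{W_2}(Q_\epsilon)-\Pi_{W_2}(Q_{1-\epsilon}).$$
The first term vanishes, because lower discs in $A_\epsilon\subset W_2$ surger $P_\epsilon$ to a sphere. The other two cancel, because the surfaces are isotopic in $W_2$.

The second side contributes $\Pi_{W_1}(Q_{1-\epsilon})$. The upper handlebody of $Q_{1-\epsilon}$ lies in $W_1$, so this equals $[Q]$ by (2) and Proposition 3.1(iii).

The total along this route is $[Q]$. By symmetry, the total along the route through $(1-\epsilon,\epsilon)$ is $[P]$. Hence $[P]=[Q]$. Either both vanish, and $P^{(r)}$ and $Q^{(r)}$ are both amalgamated, or they are the same basis element, and $P^{(r)}$ is isotopic to $Q^{(r)}$. ∎

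## 6. Proof of Theorem B

We construct covers that look, at large scale, like a square torus in which genus measures $\ell^1$ length. A Heegaard surface of small genus determines a sweepout of this torus. A winding number distinguishes that sweepout from its reflection in the diagonal.

Write $\|\cdot\|$ for the Thurston norm on $H_2\cong H^1$. The fibered classes are the integral points in the open cones over certain top-dimensional faces of the unit ball [Th]. By Gabai [Ga, §6], the norm is unchanged if singular surfaces are allowed, equals half the Gromov norm, and is multiplicative under finite covers.

### 6.1. Two lemmas on the Thurston norm

**Lemma 6.1.** *For every $\eta>0$, there are a finite cover $M$ of $M_0$, an orientation-preserving isometric involution $T$ of $M$, and a fibered class $\phi\in H^1(M;\mathbb Z)$ such that*
$$\|x\phi+y\,T^*\phi\|\ge(1-\eta)\|\phi\|\,(|x|+|y|)\qquad\text{for all }x,y\in\mathbb R.\tag{7}$$

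*Proof.* The group $\pi_1M_0$ contains a quasi-Fuchsian surface group $\pi_1S$ [KM]. It therefore contains a quasiconvex subgroup $\pi_1S*\mathbb Z$ [Ar]. Quasiconvex subgroups of $\pi_1M_0$ are virtual retracts [Ag2, HW]. So there are a finite cover $M_1$ and maps
$$S\vee S^1\to M_1\to S\vee S^1$$
whose composite is homotopic to the identity. Let $\alpha\in H_2(M_1)$ be the image of $[S]$. Let $\beta:\pi_1M_1\to\mathbb Z$ be induced by projection to $S^1$.

By [Ag1, Theorem 5.1] and [Ag2], there is a finite cover $M_2\to M_1$ in which the preimage of $\alpha$ lies in the closure of a fibered cone. Write $\beta(\pi_1M_2)=m\mathbb Z$. Let $M$ be the double cover of $M_2$ defined by $\beta\bmod 2m$, and let $T$ be its deck transformation.

The manifold $M$ covers the $2m$-fold cyclic cover $M'$ of $M_1$ defined by $\beta$. In $M'$, the surface $S$ has $2m$ lifts, with classes $\alpha_0,\dots,\alpha_{2m-1}$. The lifted retraction gives maps $M'\to S$ having any prescribed degree $\pm1$ on each lift. Since maps do not increase the Gromov norm,
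$$\Big\|\sum t_j\alpha_j\Big\|=|\chi(S)|\sum|t_j|.$$

Let $a$ be the preimage in $M$ of $\alpha_0+\dots+\alpha_{m-1}$. The map $T$ covers the shift $j\mapsto j+m$. Hence
$$\|xa+y\,Ta\|=\|a\|(|x|+|y|).$$
The class $a+Ta$ is the preimage of $\alpha$, so it lies in a closed fibered cone. This cone has the form $\{b:e(b)=\|b\|\}$ for a linear functional $e\le\|\cdot\|$. From $e(a)+e(Ta)=\|a\|+\|Ta\|$ we get $e(a)=\|a\|$, so $a$ lies in the same closed cone. Approximate $a$ by a rational class in the open cone, and clear denominators. ∎

**Lemma 6.2.** *Let $\zeta$ be a closed 2-form on $M$ with $\int_b\zeta\le\|b\|$ for all $b\in H_2(M)$. There is a constant $C$ such that every piecewise smooth map $h:S\to M$ from a compact oriented surface satisfies*
$$\int_Sh^*\zeta\le2\,\mathrm{genus}(S)+C\,\mathrm{length}(h|_{\partial S}).$$
*Here the genus is summed over components.*

*Proof.* Let $\ell$ be the boundary length, and fix a triangulation of $M$. Cone off the boundary curves shorter than the injectivity radius. Homotope the others to edge loops. This adds area $O(\ell)$ and leaves $O(\ell)$ boundary edges.

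These edges form a simplicial 1-boundary. The simplicial boundary map has a linear right inverse on its image, so this 1-boundary bounds an integral chain of $O(\ell)$ triangles. Add those triangles with reversed orientation, and glue the edges in oppositely oriented pairs. The result is a closed oriented singular surface of genus at most $\mathrm{genus}(S)+O(\ell)$. The integral of $\zeta$ has changed by $O(\ell)$. By Gabai's theorem, the new integral is at most twice the new genus. ∎

### 6.2. The covers and their scaling limit

Fix $\delta\in(0,1)$ with $\delta<\varepsilon$, and apply Lemma 6.1 with $\eta=\delta/4$. Represent $\phi$ by a smooth map $\theta_1:M\to\mathbb R/\mathbb Z$, and put $\theta_2=\theta_1\circ T$. By (7), the map
$$(\theta_1,\theta_2):M\to\mathbb T=\mathbb R^2/\mathbb Z^2$$
sends $\pi_1M$ onto a finite index subgroup $G_0\subset\mathbb Z^2$. Let $\tilde M$ be the corresponding $G_0$-cover, and let $\tilde\theta:\tilde M\to\mathbb R^2$ be a lift.

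For $n$ divisible by the index of $G_0$, put
$$M_n=\tilde M/n\mathbb Z^2,\qquad G=G_0/n\mathbb Z^2,\qquad \Theta=\tilde\theta/n:M_n\to\mathbb T,\qquad L=|G|\,\|\phi\|/n.$$
Thus $|G|$ is proportional to $n^2$, and $L$ is proportional to $n$. On $M_n$, the class $\phi/n$ is primitive and fibered, with norm $L$. Two fibres joined by two tubes form a Heegaard surface. So the Heegaard genus satisfies
$$g(M_n)\le L+3.\tag{8}$$

A fixed lift of $T$ to $\tilde M$ descends to an isometry $T_n$ of $M_n$. Under $\Theta$, it corresponds to the swap $(x,y)\mapsto(y,x)$, up to a translation of size $O(1/n)$.

Fix a compact fundamental domain for $G_0$ in $\tilde M$, and a fundamental parallelogram for $G_0$ in $\mathbb R^2$. They give tilings $\{K_\gamma\}$ of $M_n$ and $\{\square_\gamma\}$ of $\mathbb T$, indexed by $\gamma\in G$. For $u\in L^1(M_n)$, let $\bar u\in L^1(\mathbb T)$ be the function whose value on $\square_\gamma$ is the mean of $u$ on $K_\gamma$.

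Say that an integrable function $u:M_n\to\mathbb Z$ is *bounded by* a smooth map $h:\Sigma\to M_n$ of a closed oriented surface if
$$\int_{M_n}u\,d\xi=\int_\Sigma h^*\xi\qquad\text{for all 2-forms }\xi.$$
The total variation of $u$ is then at most the area of $h$.

Let $\mathcal K(k)\subset L^1(\mathbb T)$ be the set of integer-valued functions $v$ with $|D_xv|+|D_yv|\le k$. The two terms are the total variations in the coordinate directions. All distances below are in $L^1(\mathbb T)$.

**Lemma 6.3.** *Fix $k>0$. Suppose $u_n:M_n\to\mathbb Z$ is bounded by a map $h_n$ of a surface of genus $g_n\le kL$, with area at most $4\pi g_n$. Then*
$$\operatorname{dist}\Big(\bar u_n,\ \mathcal K\big(\tfrac{2k}{1-\eta}\big)\Big)\to0.$$
*Also, $\overline{u_n\circ T_n^{-1}}$ is within $O(1/n)$ of the function obtained from $\bar u_n$ by swapping the coordinates.*

*Proof.* Enlarge the fundamental domain to a fixed bounded connected smooth domain that contains its translates by the basis vectors of $G_0$ and their negatives. Let $m_\gamma\in\mathbb Z$ be a median of $u_n$ on the enlargement of $K_\gamma$. Apply the Poincaré inequality on each enlargement and sum over $\gamma$. This gives
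$$\sum_\gamma\int_{K_\gamma}|u_n-m_\gamma|+\sum_{\gamma\sim\gamma'}|m_\gamma-m_{\gamma'}|=O(n),\tag{9}$$
where $\gamma\sim\gamma'$ means that the parallelograms share an edge.

Let $v_n$ equal $m_\gamma$ on $\square_\gamma$. By (9), the $v_n$ have bounded total variation, and $\|\bar u_n-v_n\|_1=O(1/n)$. The statement about $T_n$ also follows from (9), since $T_n$ carries each tile into boundedly many tiles near the swapped position.

Adding an integer constant to $u_n$ changes neither the hypothesis nor the conclusion. So we may assume that $v_n$ is bounded in $L^1$. By compactness in $BV$, every subsequence has a further subsequence converging to an integer-valued function $v$. It suffices to prove that
$$\int_{\mathbb T}v\operatorname{div}\sigma\le\frac{2k}{1-\eta}\qquad\text{for every smooth }\sigma=(\sigma_1,\sigma_2):\mathbb T\to[-1,1]^2.\tag{10}$$

By (7) and the Hahn–Banach theorem, for each $j=(j_1,j_2)\in\{\pm1\}^2$ there is a form $\zeta_j$ as in Lemma 6.2 with
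$$\int_Md\theta_i\wedge\zeta_j=j_i(1-\eta)\|\phi\|,\qquad i=1,2.$$
Pull these forms back to $M_n$, and put
$$\mu_j=\tfrac14(1+j_1\sigma_1)(1+j_2\sigma_2),\qquad \xi=\sum_j(\mu_j\circ\Theta)\,\zeta_j.$$

For $(a_1,a_2)\in[-1,1]^2$, cut the domain of $h_n$ into four regions $\Sigma_j$ according to the signs of the two functions $\sigma_i\circ\Theta\circ h_n-a_i$. For almost every $(a_1,a_2)$, these regions are surfaces with corners, and their genera sum to at most $g_n$. The average of $\sum_j\int_{\Sigma_j}h_n^*\zeta_j$ over $(a_1,a_2)$ is $\int h_n^*\xi$.

The functions $\sigma_i\circ\Theta$ have Lipschitz constant $O(1/n)$, and $h_n$ has area $O(n)$. By the coarea formula, the average length of the images of the cuts is $O(1)$. Projecting to $M$ and applying Lemma 6.2 gives
$$\int h_n^*\xi\le2g_n+O(1).\tag{11}$$

On the other hand, $d\xi$ is pointwise $O(1/n)$. Since $\sum_jj_i\mu_j=\sigma_i$, for any point $z\in\square_\gamma$ we have
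$$\int_{K_\gamma}d\xi=\frac{(1-\eta)\|\phi\|}{n}\operatorname{div}\sigma(z)+O(n^{-2}).$$
Combining this with (9), we obtain
$$\int h_n^*\xi=\int u_n\,d\xi=(1-\eta)L\int_{\mathbb T}v_n\operatorname{div}\sigma+O(1).$$
Compare with (11), divide by $L$, and let $n\to\infty$. This proves (10). ∎

### 6.3. A winding number

Put $\mathcal K=\mathcal K(4-\delta)$. Since $(4-2\delta)/(1-\eta)\le4-\delta$, Lemma 6.3 with $k=2-\delta$ gives convergence to $\mathcal K$.

Define four subsets of $\mathcal K$. A function $v$ lies in $\mathcal H_0$ if $v\le0$ almost everywhere on a union of horizontal circles of measure at least $\delta/8$. It lies in $\mathcal H_1$ if the same holds with $v\ge1$. Define $\mathcal V_0$ and $\mathcal V_1$ in the same way, using vertical circles. These sets have three properties.

1. *They cover $\mathcal K$.* One of $|D_xv|$ and $|D_yv|$ is at most $2-\delta/2$. A nonconstant integer-valued function on a circle has variation at least $2$. So the circles in that direction on which $v$ is constant have measure at least $\delta/4$.

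2. *They are closed.* An $L^1$-convergent sequence has a subsequence that converges on almost every circle. The upper limit of sets of measure at least $\delta/8$ has measure at least $\delta/8$.

3. *The number $\rho=\operatorname{dist}(\mathcal H_0,\mathcal V_1)=\operatorname{dist}(\mathcal V_0,\mathcal H_1)$ is positive.* The sets $\mathcal H_0$ and $\mathcal V_1$ are disjoint, because horizontal and vertical circles cross. By the Poincaré inequality, the mean of $v$ is bounded above on $\mathcal H_0$ and below on $\mathcal V_1$. Closed subsets of $\mathcal K$ with bounded mean are compact.

It follows that the map
$$\Psi(v)=\big(\operatorname{dist}(v,\mathcal H_0)-\operatorname{dist}(v,\mathcal V_1),\ \operatorname{dist}(v,\mathcal V_0)-\operatorname{dist}(v,\mathcal H_1)\big)\in\mathbb R^2$$
is bounded away from zero on the $\rho/4$-neighbourhood of $\mathcal K$. For some $b>0$ we have $\Psi(0)=(-b,-b)$ and $\Psi(1)=(b,b)$. So along any path from $0$ to $1$ in this neighbourhood, the argument of $\Psi$ changes by an **odd multiple of $\pi$**.

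Swapping the coordinates of $\mathbb T$ replaces $\Psi$ by $(\Psi_2,\Psi_1)$. Replacing $v$ by $1-v$ replaces $\Psi$ by $(-\Psi_2,-\Psi_1)$. Both are reflections of the plane.

**Proposition 6.4.** *For large $n$, no Heegaard surface $R\subset M_n$ of genus $g\le(2-\delta)L$ is isotopic to $T_n(R)$, even as an unoriented surface.*

*Proof.* Let $V$ and $W$ be the handlebodies of $R$. All maps $h:R\to M_n$ below are smooth and homotopic to the inclusion.

*Degree functions.* Let $u_h$ be the local degree of an extension of $h$ over $V$. It does not depend on the extension. Indeed, the double of $V$ has free fundamental group, so every map from it to the aspherical manifold $M_n$ has degree zero. The function $u_h$ is bounded by $h$, and varies continuously in $L^1$ as $h$ varies in $C^1$. Using $W$ in place of $V$ gives $1-u_h$.

*Collapsed maps.* Let $\mathcal X_V$ be the set of restrictions to $R$ of smooth maps $V\to M_n$ that are homotopic to the inclusion and have rank at most one everywhere. This set is nonempty and path connected. To see this, take a smooth homotopy $\varrho_t:V\to V$ from the identity to a map $\varrho_1$ onto a spine. Any map $a$ of the stated kind is joined to $a\varrho_1$ through the maps $a\varrho_t$. A homotopy $a_t$ between two such maps gives a path $a_t\varrho_1$ of maps of rank at most one.

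Define $\mathcal X_W$ similarly. Then $u_h=0$ on $\mathcal X_V$, and $u_h=1$ on $\mathcal X_W$.

*A path of small area.* For each Riemannian metric $\nu$ on $R$, there is a unique harmonic map $h_\nu$ in our homotopy class. It minimizes energy, depends smoothly on $\nu$, and has area at most $4\pi(g-1)$; see [HTT, §5].

Given $e\in\mathcal X_V$, let $\nu$ be the pullback of the metric of $M_n$ by $e$, plus a very small multiple of a fixed metric on $R$. The $\nu$-energy of $e$ is at most the area of $\nu$, which we may take to be less than $1$. Energy bounds area, and is convex along geodesic homotopies. So the geodesic homotopy from $e$ to $h_\nu$ consists of maps of area less than $1$. Do the same for some $e'\in\mathcal X_W$, obtaining a metric $\nu'$. Join $h_\nu$ to $h_{\nu'}$ through harmonic maps, using the straight segment of metrics.

We obtain a path from $\mathcal X_V$ to $\mathcal X_W$ through maps of area at most $4\pi g$. Since $\mathcal X_V$ and $\mathcal X_W$ are path connected, any two paths constructed this way are homotopic through such paths.

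*The invariant.* Lemma 6.3 applies to arbitrary sequences, so its conclusions are uniform. For large $n$, therefore, $\bar u_h$ traces a path from $0$ to $1$ as close to $\mathcal K$ as we wish. Let $w(R)$ be the change in the argument of $\Psi(\bar u_h)$ along it. This is an odd multiple of $\pi$, and it depends only on the isotopy class of the splitting.

Exchanging $V$ and $W$ reverses the path and replaces $u_h$ by $1-u_h$. Each of these changes the sign of $w$. So $w(R)$ is an invariant of the unoriented surface.

Applying $T_n$ replaces $\bar u_h$ by its coordinate swap, up to an error $O(1/n)$ that vanishes at the endpoints. Hence
$$w(T_nR)=-w(R)\ne w(R).\qquad∎$$

*Proof of Theorem B.* Let $R$ be a minimal genus Heegaard surface of $M_n$. Stabilization commutes with $T_n$. By Proposition 6.4, every common stabilization of the unoriented surfaces $R$ and $T_n(R)$ has genus greater than $(2-\delta)L$. By (8), this exceeds $(2-\varepsilon)g(M_n)$ for large $n$.

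It remains to see that $g(M_n)\to\infty$. For a sufficiently small fixed $k$, the Poincaré inequality puts every function in $\mathcal K(2k/(1-\eta))$ within $1/4$ of an integer constant. Suppose $g(M_n)\le kL$ for arbitrarily large $n$. By Lemma 6.3, the path constructed above would then stay within $1/3$ of the integer constants while running from $0$ to $1$. This is impossible. So $g(M_n)>kL$ for all large $n$. ∎
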